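\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Lyapunov exponents and eigenvalues]{Lyapunov exponents and eigenvalues of products of matrices along analytic dynamical systems}
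\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a real-analytic diffeomorphism of a compact manifold or of a Euclidean space, $\mu$ a compactly supported ergodic measure, and $A$ an analytic function with values in $GL_d(\R)$, for instance the Jacobian matrix of $f$. Write $\sigma_p(n)$ for the singular values and $\lambda_p(n)$ for the eigenvalues of $A(f^{n-1}x)\cdots A(x)$, arranged by decreasing modulus. By Oseledets' theorem, $\frac1n\log\sigma_p(n)$ tends almost everywhere to the Lyapunov exponent $\gamma_p$. Goldhirsch, Sulem and Orszag conjectured in 1987 that the eigenvalues generically grow at the same rates. We prove that whenever $\mu$ has the $K$-property, for almost every $x$ and all $1\le p\le d$,
$$
\lim_{n\to\infty}\frac1n\log|\lambda_p(n)|=\gamma_p .
$$
No genericity, irreducibility, hyperbolicity or rate of mixing is assumed. The theorem applies to the Lorenz attractor and to every totally ergodic hyperbolic SRB measure. For an arbitrary ergodic measure the limit holds along almost all multiples of a fixed integer. The theorem is false for $C^\infty$ diffeomorphisms, and it is false for analytic systems that are only totally ergodic with positive entropy.
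\end{abstract}

\maketitle

\section{Introduction}

The Lyapunov exponents of a dynamical system $f$ are the growth rates of the singular values of the stability matrix $Df^n(x)$. Goldhirsch, Sulem and Orszag \cite{GSO} considered the growth rates of its eigenvalues, now called stability exponents, and conjectured that the two families generically coincide. Cohen \cite{Cohen} raised the corresponding question for the spectral radius of a product of random matrices.

For independent factors much is known. Guivarc'h \cite{Gui}, Benoist and Quint \cite{BQ} and Reddy \cite{Reddy} proved the equality under irreducibility and moment conditions, and \cite{Reddy} also identifies the fluctuations of the eigenvalues with those of the singular values. Aoun and Sert \cite{AS} removed irreducibility under a second moment. P\'eneau \cite{Pen} treated the strongly irreducible proximal case under a first moment.

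The conjecture, however, concerns matrices produced by a deterministic orbit, and there much less is known. For a general stationary sequence, the upper limit of the growth rate of the spectral radius is the first Lyapunov exponent (Avila and Bochi \cite{AB}, Morris \cite{Morris}). The limit can fail to exist even for Markov sequences \cite{AB,AS}. Mart\'{\i}nez Ramos \cite{MR} obtained the limit for locally constant cocycles over subshifts of finite type, with Gibbs measures and strong irreducibility, using large deviation estimates. None of these results gives the limit for the derivative of a non-uniformly hyperbolic map.

We prove the conjecture for analytic systems with the $K$-property, with no genericity assumption. Precisely, Theorem \ref{thm:all} says that for every analytic diffeomorphism, every compactly supported $K$-measure and every analytic cocycle,
\begin{equation}\label{eq:main}
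\lim_{n\to\infty}\frac1n\log|\lambda_p(n)|=\gamma_p\qquad(1\le p\le d)
\end{equation}
almost everywhere. Every Bernoulli measure is a $K$-measure, so this covers the standard chaotic models (Corollary \ref{cor:examples}). Theorem \ref{thm:ergodic} gives a weaker form of \eqref{eq:main} for every ergodic measure, and a limit law comparing eigenvalues with singular values for every mixing measure. Examples \ref{ex:smooth} and \ref{ex:K} show that neither analyticity nor the $K$-property can be omitted from Theorem \ref{thm:all}. We do not treat non-invertible maps, and we do not know whether mixing alone implies \eqref{eq:main} almost everywhere.

As in \cite{Gui,AB,Reddy,AS}, the problem is to bound from below the angle between the most expanded direction at time $n$ and the slow hyperplane at time $0$. For independent matrices the two are nearly independent, and the bound comes from regularity of the stationary measure. Here we move the initial point along its stable manifold. This hardly changes the direction at time $n$, but it moves the hyperplane. The main lemma (Lemma \ref{lem:main}) shows that, off a small set, the conditional measures on stable manifolds give polynomially small mass to the sets where an analytic function is small. It is an estimate of the kind known for self-similar measures \cite{KLW}, and it holds for every $K$-measure of every analytic diffeomorphism. Its proof uses the Noetherian property of analytic functions in place of irreducibility, and compactness of composition operators in place of a spectral gap. The analytic envelope of an invariant measure has been used before, in another setting, in \cite{AEM}.

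Section \ref{sec:facts} contains the definitions and the facts that we quote. In Section \ref{sec:theorems} we prove the main lemma, deduce the result first for the largest eigenvalue and then for all of them, and end with applications and counterexamples.

\section{Definitions and Facts}\label{sec:facts}

Analytic always means real-analytic. Throughout, $M$ is a compact analytic manifold without boundary or a Euclidean space, and $f:M\to M$ is an analytic diffeomorphism. The measure $\mu$ is an ergodic $f$-invariant Borel probability with compact support, and $A:M\to GL_d(\R)$ is analytic. We set
$$S_n(x)=A(f^{n-1}x)\cdots A(fx)A(x).$$
If $M=\R^d$ or $\T^d$ and $A=Df$, then $S_n=Df^n$. Complex matrices are included by regarding $\C^d$ as $\R^{2d}$. Let $\sigma_1(n)\ge\dots\ge\sigma_d(n)$ be the singular values of $S_n(x)$, and let $\lambda_1(n),\dots,\lambda_d(n)$ be its eigenvalues in decreasing order of modulus.

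\begin{definition}
The {\bf Lyapunov exponents} $\gamma_1\ge\dots\ge\gamma_d$ are the almost everywhere constant limits of $\frac1n\log\sigma_p(n)$. The {\bf stability exponents} at $x$ are the limits of $\frac1n\log|\lambda_p(n)|$, when these exist.
\end{definition}

\begin{definition}
An invariant probability is a {\bf $K$-measure} if its Pinsker $\sigma$-algebra is trivial, that is, if every non-trivial factor has positive entropy. It is {\bf totally ergodic} if it is ergodic for every positive power of the map.
\end{definition}

Bernoulli measures are $K$-measures, $K$-measures are mixing, and mixing measures are totally ergodic. The following is part of Oseledets' theorem (see \cite{BP}).

\begin{fact}\label{fact:oseledets}
Suppose $\gamma_1>\gamma_2$. There are measurable unit vectors $v(x)$ and $\xi(x)$, not orthogonal to each other, such that the splitting $\R^d=\R v(x)\oplus\xi(x)^\perp$ is invariant under $A$, and almost everywhere
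$$
\tfrac1n\log\|S_n(x)v(x)\|\to\gamma_1,\qquad
\tfrac1n\log\|S_n(x)|_{\xi(x)^\perp}\|\to\gamma_2,\qquad
\tfrac1n\log|\langle\xi(f^nx),v(f^nx)\rangle|\to0 .
$$
\end{fact}

Decomposing a vector along this splitting, we obtain scalars $\beta_n$ and matrices $R_n$ with
\begin{equation}\label{eq:rankone}
S_n(x)=\beta_n\bigl(v(f^nx)\,\xi(x)^*+R_n\bigr),\qquad
\tfrac1n\log|\beta_n|\to\gamma_1,\qquad
\limsup\tfrac1n\log\|R_n\|<0 .
\end{equation}

\begin{remark}\label{rem:wedge}
The exterior power $\wedge^pA$ is again analytic. The norm of $\wedge^pS_n$ is $\sigma_1(n)\cdots\sigma_p(n)$, and its spectral radius is $|\lambda_1(n)\cdots\lambda_p(n)|$. For $p<d$, its first two Lyapunov exponents differ by $\gamma_p-\gamma_{p+1}$.
\end{remark}

By an {\bf analytic set} in an analytic manifold $N$ we mean the common zero set of a family of functions analytic on all of $N$.

\begin{fact}\label{fact:noether}
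If $Z_1\supset Z_2\supset\cdots$ are analytic sets in $N$ and $X\subset N$ is compact, then $Z_j\cap X$ is eventually independent of $j$.
\end{fact}

This follows from Frisch's theorem \cite[Th\'eor\`eme (I,9)]{Frisch} that the ring of germs of analytic functions along a closed cube is Noetherian. Cover $X$ by finitely many coordinate cubes, and on each of them consider the ideals generated by the global functions that vanish on $Z_j$.

We shall apply smooth ergodic theory to an extension of $f$, so we allow a slightly larger class of spaces.

\begin{definition}
An {\bf analytic system} $(N,F,m)$ consists of an analytic diffeomorphism $F$ of an analytic manifold $N$ and an ergodic invariant probability $m$ with compact support $X$. We require that, on a neighbourhood of $X$, the map $F$ can be identified with the restriction of a $C^\infty$ diffeomorphism of a compact manifold.
\end{definition}

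The last requirement only allows us to quote Pesin theory in its usual form. Stable manifolds $W^s(x)$ are taken in the compact manifold, and only their parts near $X$ matter. We write $T=F^{-1}$. Let $s$ be the number of negative Lyapunov exponents of $DF$. If $m$ is a $K$-measure and not a point mass, its entropy is positive, so $s\ge1$ by Ruelle's inequality. Let $\B$ be the open unit ball of $\C^s$, and $\B_\R=\B\cap\R^s$.

\begin{fact}\label{fact:charts}
Let $(N,F,m)$ be an analytic system with $s\ge1$, and let $\cP$ be a finite-dimensional space of analytic functions on $N$. There are $\theta\in(0,1)$ and maps $\varphi_x:\B_\R\to N$ and $g_x:\B\to\B$, measurable in $x$, such that for almost every $x$ the following hold, with bounds independent of $x$.
\begin{enumerate}
\item[(a)] $\varphi_x$ is a Lipschitz embedding onto an open subset of $W^s(x)$, and $\varphi_x(0)=x$.
\item[(b)] $g_x$ is holomorphic, preserves $\B_\R$, and satisfies $F\circ\varphi_{Tx}=\varphi_x\circ g_x$ on $\B_\R$. Moreover $\|g_x(z)\|\le\theta\|z\|$, and $Dg_x(0)^{-1}$ is bounded.
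\item[(c)] For each $P\in\cP$, the function $P\circ\varphi_x$ has a bounded holomorphic extension to $\B$.
\item[(d)] Each compact subset of $W^s(x)$ is mapped by $F^n$ into $\varphi_{F^nx}(\B_\R)$ for large $n$.
\end{enumerate}
\end{fact}

This is the stable manifold theorem in Lyapunov charts (see \cite[\S2]{LY}, \cite{BP}); only the holomorphy needs comment. Cover $X$ by finitely many analytic coordinate patches. In these, $F$ and a basis of $\cP$ have bounded holomorphic extensions to complex balls of a fixed radius about the points of $X$. A Lyapunov chart is an affine map of small norm followed by one of these coordinate maps. The estimate on the nonlinear part of $F$ in such charts uses only a bound on second derivatives. So, after all the charts are shrunk by a constant factor, it holds on their complexifications. The local stable manifolds are the graphs of the uniform limits of iterated graph transforms of the zero function. These iterates are holomorphic, $1$-Lipschitz and real at real points, and hence so are their limits. We take for $\varphi_x$ the graph map followed by the chart, and for $g_x$ the stable component of $F$ on the graph at $Tx$. Then $Dg_x(0)$ is the stable block of the linear part, whose inverse is bounded.

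The next fact is \cite[Lemma 3.1.1 and Theorem B]{LY}, applied to $F^{-1}$. The construction goes back to \cite{LS}. Its atoms lie in iterates of local stable discs, which gives the relative compactness. Zero exponents are allowed.

\begin{fact}\label{fact:partition}
Every analytic system with $s\ge1$ has a measurable partition $\eta$ such that
\begin{enumerate}
\item[(a)] for almost every $x$, the atom $\eta(x)$ is a relatively compact neighbourhood of $x$ in $W^s(x)$;
\item[(b)] $F\eta$ refines $\eta$;
\item[(c)] the $\sigma$-algebras of the partitions $F^{-n}\eta$ decrease to the Pinsker $\sigma$-algebra.
\end{enumerate}
\end{fact}

Put $\eta_j=F^j\eta$ for $j\in\Z$. Let $\nu^j_x$ be the conditional measure of $m$ on $\eta_j(x)$, and write $\nu_x=\nu_x^0$. Then $\nu^j_x=F^j_*\nu_{T^jx}$. Inclusions and diameters of atoms are understood up to null sets of their conditional measures. We discard an invariant null set whenever convenient, so that almost sure statements hold along whole orbits.

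\begin{remark}\label{rem:atoms}
We record two consequences. First, let $j\le k$. Stable manifolds are second countable, so by Fact \ref{fact:partition}(a) an atom of $\eta_j$ consists, up to a null set, of countably many atoms of $\eta_k$. Hence $\nu^k_x$ is the normalised restriction of $\nu^j_x$ to $\eta_k(x)$.

Second, for almost every $x$ there is $n$ with $F^n\eta(x)\subset\varphi_{F^nx}(\B_\R)$. By Fact \ref{fact:charts}(b),
\begin{equation}\label{eq:diam}
\diam F^k\eta(x)=O(\theta^k)\qquad(k\to\infty).
\end{equation}
Some fixed $n$ works on a set of positive measure, and for almost every $x$ the point $T^jx$ lies in that set for infinitely many $j\ge n$. For those $j$ we have $\eta_j(x)\subset\varphi_x(\theta^{j-n}\B_\R)$. Therefore the atoms $\eta_j(x)$ shrink to $x$ in the topology of $W^s(x)$ as $j\to\infty$.
\end{remark}

\section{Lemmas and Theorems}\label{sec:theorems}

Up to the end of the proof of Lemma \ref{lem:main}, $(N,F,m)$ is an analytic system, $m$ is a $K$-measure that is not a point mass, and $\cP$ is a finite-dimensional space of analytic functions on $N$. We write $\|P\|=\sup_X|P|$. Our first goal is the following.

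\begin{lemma}[Main lemma]\label{lem:main}
For every $\eps>0$ there are a set $G$ with $m(G)>1-\eps$ and constants $C,\alpha>0$ such that, for almost every $x$,
$$
\nu_x\{y\in G:\ |P(y)|<t\|P\|\}\le Ct^\alpha\qquad\text{for all }P\in\cP\text{ and }t>0 .
$$
\end{lemma}

Only the values of $P$ on $X$ appear here. So we may replace $\cP$ by a complement of the subspace of functions vanishing on $X$, and assume that $\|\cdot\|$ is a norm on $\cP$. The proof needs three preliminary lemmas. The first is an identity principle. It is the only place where we use the $K$-property, apart from ergodicity and the inequality $s\ge1$.

\begin{lemma}\label{lem:identity}
For almost every $x$ the following holds. If $P\in\cP$ vanishes $\nu^j_x$-almost everywhere for some $j$, then $P=0$.
\end{lemma}

\begin{proof}
Let $\cA$ be the linear span of the functions $P\circ F^n$ with $P\in\cP$ and $n\in\Z$. Put
$$I_j(x)=\{P\in\cA:\ P=0\quad\nu^j_x\text{-a.e.}\},\qquad D_j=\{x:\ I_j(x)=I_{j+1}(x)\}.$$
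The space $\cA$ is an increasing union of finite-dimensional spaces, on each of which $I_j(x)$ is the kernel of the quadratic form $\int P^2\,d\nu^j_x$. Hence $D_j$ is measurable.

By Remark \ref{rem:atoms}, $I_j(x)\subset I_{j+1}(x)$. So the common zero sets $Z_j$ of the $I_j(x)$ decrease, and Fact \ref{fact:noether} gives $Z_j\cap X=Z_{j+1}\cap X$ for large $j$. Since $\supp\nu^j_x\subset Z_j\cap X$, this equality implies $I_{j+1}(x)\subset I_j(x)$. Thus almost every $x$ lies in $D_j$ for all large $j$, and $m(D_j)\to1$.

Composition with $F^j$ is a bijection of $\cA$, and it maps $I_j(x)$ onto $I_0(T^jx)$ and $I_{j+1}(x)$ onto $I_1(T^jx)$. Hence $D_j=F^jD_0$, and $m(D_j)$ does not depend on $j$. It follows that $m(D_j)=1$ for all $j\in\Z$. So for almost every $x$ the space $I_j(x)$ does not depend on $j\in\Z$.

By Fact \ref{fact:partition}(c) and the reverse martingale theorem, for almost every $x$,
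$$\int P^2\,d\nu^j_x\longrightarrow\int P^2\,dm\qquad(j\to-\infty).$$
This holds for all $P\in\cP$ at once, because $\cP$ is finite-dimensional. So an element of $\cP\cap I_j(x)$ vanishes $m$-almost everywhere, and therefore on $X$.
\end{proof}

We now measure the size of a function on smaller and smaller atoms. Fix $\theta'\in(\theta,1)$. Let $\tau_x$ be the measure on $\{z\in\R^s:\|z\|\le\theta'\}$ given by $\tau_x(E)=\nu_x(\varphi_xE)$. Its mass is at most $1$. For Borel subsets $E$ of this ball we have
$$\tau_{Tx}(g_x^{-1}E)\le\nu_{Tx}(F^{-1}\varphi_xE)=\nu^1_x(\varphi_xE),$$
and so
\begin{equation}\label{eq:ac}
(g_x)_*\tau_{Tx}\ll\tau_x .
\end{equation}
Let $\cH$ be the Hilbert space of square integrable holomorphic functions on $\B$. Define
$$
\cN_x=\{h\in\cH:\ h=0\quad\tau_x\text{-a.e.}\},\qquad |h|_x=\dist(h,\cN_x),\qquad U_xh=h\circ g_x .
$$
The space $\cN_x$ is the kernel of the bounded form $\int|h|^2d\tau_x$. Hence it is closed, and the orthogonal projection onto it is measurable in $x$. By the Cauchy estimates there is $C_0\ge1$ such that the supremum and the Lipschitz constant of $h$ on $\{\|z\|\le\theta'\}$, and also $\|U_xh\|_\cH$, are at most $C_0\|h\|_\cH$. By \eqref{eq:ac}, $U_x\cN_x\subset\cN_{Tx}$. Therefore $|U_xh|_{Tx}\le C_0|h|_x$.

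For $P\in\cP$, let $h_0\in\cH$ be the extension of $P\circ\varphi_x$, and set $h_{j+1}=U_{T^jx}h_j$. By Fact \ref{fact:charts}(b),
\begin{equation}\label{eq:hj}
h_j=P\circ F^j\circ\varphi_{T^jx}\quad\text{on }\B_\R .
\end{equation}
Put $a_j(P,x)=|h_j|_{T^jx}$. For some constant $C_1\ge1$,
\begin{equation}\label{eq:upper}
a_0(P,x)\le C_1\|P\|,\qquad a_{j+1}(P,x)\le C_0\,a_j(P,x).
\end{equation}

\begin{lemma}\label{lem:lower}
There is a measurable, almost everywhere finite function $b(x)$ such that
$$a_j(P,x)\ge e^{-b(x)(j+1)}\|P\|\qquad\text{for all }j\ge0\text{ and }P\in\cP .$$
\end{lemma}

\begin{proof}
For $D\ge0$, let $J_Dh$ be the Taylor polynomial of degree $D$ of $h$ at $0$, and put $V_x^D=J_D\cN_x$. Since $g_x(0)=0$, we have $J_DU_x=\Gamma_xJ_D$ for a linear map $\Gamma_x$ of the space of polynomials of degree at most $D$. This map is block triangular with respect to the degree. Its entries are bounded by the Cauchy estimates, and its diagonal blocks are induced by $Dg_x(0)$. So it is invertible, and $\|\Gamma_x^{-1}\|\le c_D$ for a constant $c_D$.

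We have $\Gamma_xV^D_x\subset V^D_{Tx}$. The measurable function $\dim V^D_x$ therefore does not decrease under $T$, so it is constant almost everywhere. Hence $\Gamma_xV_x^D=V_{Tx}^D$, and
$$
\|J_D\|\,a_j(P,x)\ge\dist\bigl(J_Dh_j,V^D_{T^jx}\bigr)\ge c_D^{-j}\dist\bigl(J_Dh_0,V^D_x\bigr).
$$
It remains to find $D=D(x)$ for which the last distance is a norm on $\cP$. That is, the subspace
$$\cP_D=\{P\in\cP:\ J_D(P\circ\varphi_x)\in V_x^D\}$$
should be zero. These subspaces decrease with $D$, so it suffices to show that their intersection is zero.

Let $P$ belong to every $\cP_D$. In the Noetherian local ring of convergent power series at $0\in\C^s$, let $\mathfrak m$ be the maximal ideal and $\mathfrak a$ the ideal generated by $\cN_x$. The germ of $P\circ\varphi_x$ lies in $\mathfrak a+\mathfrak m^{D+1}$ for every $D$. By Krull's intersection theorem it lies in $\mathfrak a$. So $P\circ\varphi_x$ vanishes $\tau_x$-almost everywhere near $0$. Since the atoms $\eta_j(x)$ shrink to $x$, the function $P$ vanishes $\nu^j_x$-almost everywhere for large $j$. Lemma \ref{lem:identity} gives $P=0$.

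The least admissible $b(x)\ge0$ is a supremum of countably many measurable functions, so it is measurable.
\end{proof}

By Lemma \ref{lem:lower}, the sequence $a_j$ cannot drop sharply at many steps. At a step where it does not drop sharply, the function is large on a definite part of the atom.

\begin{lemma}\label{lem:holes}
For every $c>0$ there are an integer $L\ge1$, constants $\omega,\kappa\in(0,1)$ and a set $G_0$ with $m(G_0)>3/4$, with the following property. Let $x\in G_0$, and let $h\in\cH$ satisfy $|U_xh|_{Tx}>c|h|_x$. Then the atoms of $\eta_L$ that lie in $\eta(x)\cap\varphi_x(\B_\R)$, and on which $|h\circ\varphi_x^{-1}|\ge\kappa|h|_x$ almost everywhere, have total $\nu_x$-measure at least $\omega$.
\end{lemma}

\begin{proof}
Define
$$
\rho(x)=\inf\Bigl\{\int_{\|z\|\le\theta}|h|^2\,d\tau_x:\ \|h\|_\cH\le1,\ |U_xh|_{Tx}>c\Bigr\},
$$
with $\rho(x)=1$ if there is no such $h$. The infimum can be taken over a countable dense subset of the unit ball, so $\rho$ is measurable.

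We claim that $\rho(x)>0$. Otherwise, a minimising sequence $u_i$ has a subsequence converging locally uniformly to some $u\in\cH$, and $u$ vanishes $\tau_x$-almost everywhere on $\{\|z\|\le\theta\}$. Since $g_x$ maps $\B$ into this compact set, $U_xu_i\to U_xu$ in $\cH$ along the subsequence. Also $U_xu\in\cN_{Tx}$ by \eqref{eq:ac}. This contradicts $|U_xu_i|_{Tx}>c$.

Choose $\rho_0\in(0,1)$ with $m\{\rho\ge\rho_0\}>7/8$, and set
$$
\omega=\frac{\rho_0}{4C_0^2},\qquad\kappa=\frac{\sqrt{\rho_0}}2,\qquad r=\min\Bigl(\theta'-\theta,\frac{\sqrt{\rho_0}}{5C_0}\Bigr).
$$
Let $e_L(x)$ be the $\tau_x$-measure of the set of $z$ with $\|z\|\le\theta$ for which $\eta_L(\varphi_x(z))$ is not contained in the $\varphi_x$-image of the real ball of radius $r$ about $z$. The set $\varphi_x(\B_\R)$ is open in $W^s(x)$ and the atoms shrink to points, so $e_L(x)\to0$ almost everywhere. Choose $L$ with $m\{e_L\le\omega\}>7/8$, and let $G_0=\{\rho\ge\rho_0,\ e_L\le\omega\}$.

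Take $x$ and $h$ as in the statement. Then $|h|_x>0$. Adding an element of $\cN_x$ to $h$ changes neither $|h|_x$, nor $|U_xh|_{Tx}$, nor the values of $h$ outside a $\tau_x$-null set. After doing so and rescaling, we may assume $\|h\|_\cH=|h|_x=1$. Then $\int_{\|z\|\le\theta}|h|^2d\tau_x\ge\rho_0$, while $|h|\le C_0$ on the domain of integration. Hence
$$\tau_x\{z:\ \|z\|\le\theta,\ |h(z)|^2\ge\rho_0/2\}\ge\frac{\rho_0}{2C_0^2}=2\omega .$$
The ball of radius $r$ about a point of this set lies in $\{\|z\|\le\theta'\}$, and on it $|h|\ge\sqrt{\rho_0/2}-\sqrt{\rho_0}/5\ge\kappa$. Removing the points counted by $e_L(x)$ leaves a set of measure at least $\omega$, and the atoms of $\eta_L$ through its image are as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Choose $b\ge1$ with $m\{y:b(y)\le b\}>1-\eps/2$. Put $c=(C_0C_1e^{2b})^{-4}$, and apply Lemma \ref{lem:holes} with this $c$. By the theorems of Birkhoff and Egorov, there are $k_0\ge1$ and a set $G$ with $m(G)>1-\eps$ such that every $y\in G$ satisfies
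$$
b(y)\le b\qquad\text{and}\qquad\#\{0\le j<k:\ T^jy\in G_0\}\ge3k/4\quad\text{for all }k\ge k_0 .
$$
Fix $P\ne0$ and $k\ge k_0$, and let
$$E=\{y\in G:\ |P(y)|<\kappa e^{-bk}\|P\|\}.$$
Fix a typical atom of $\eta$, with conditional measure $\nu$. The null sets discarded in this proof do not depend on $P$. Call an atom $Q$ of $\eta_j$ inside it \emph{porous} if the atoms of $\eta_{j+L}$ in $Q$ that meet $E$ in a $\nu$-null set have total measure at least $\omega\nu(Q)$.

\smallskip
{\bf Step 1: points of $E$ lie in many porous atoms.}
Let $y\in G$, and write $a_j=a_j(P,y)$. Let $n$ be the number of indices $0\le j<k$ with $a_{j+1}\le ca_j$. By Lemma \ref{lem:lower} and \eqref{eq:upper},
$$e^{-2bk}\|P\|\le a_k\le c^{\,n}C_0^kC_1\|P\|,$$
so $n\le k/4$. Consequently at least $k/2$ of the indices $0\le j<k$ satisfy both $T^jy\in G_0$ and $a_{j+1}>ca_j$.

For such a $j$, apply Lemma \ref{lem:holes} to $h_j$ at the point $T^jy$, and push the result forward by $F^j$ using \eqref{eq:hj}. We obtain atoms of $\eta_{j+L}$, filling a proportion at least $\omega$ of $\eta_j(y)$, on which almost everywhere
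$$|P|\ge\kappa a_j\ge\kappa e^{-bk}\|P\| .$$
So $\eta_j(y)$ is porous. Thus, for $\nu$-almost every $y\in E$, at least $k/2$ of the atoms $\eta_0(y),\dots,\eta_{k-1}(y)$ are porous.

\smallskip
{\bf Step 2: the measure of $E$.}
Fix $0\le\ell<L$. Let $n_i(y)$ be the number of porous atoms among the $\eta_{\ell+i'L}(y)$ with $0\le i'<i$. Define
$$
Y_i(y)=\begin{cases}(1-\omega)^{-n_i(y)}&\text{if }\nu\bigl(E\cap\eta_{\ell+iL}(y)\bigr)>0,\\ 0&\text{otherwise.}\end{cases}
$$
By the definition of a porous atom, $(Y_i)$ is a supermartingale under $\nu$ for the partitions $\eta_{\ell+iL}$. Hence $\int Y_k\,d\nu\le1$. By Step 1, for almost every $y\in E$ there is an $\ell$ with $n_k(y)\ge k/(2L)$, and for that $\ell$ we have $Y_k(y)\ge(1-\omega)^{-k/(2L)}$. Markov's inequality and a sum over $\ell$ give
$$\nu(E)\le L(1-\omega)^{k/(2L)} .$$
This is the required bound at $t=\kappa e^{-bk}$, with $\alpha=-\log(1-\omega)/(2Lb)$. The bound for all $t>0$ follows by monotonicity, after enlarging $C$.
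\end{proof}

We return to $(M,f,\mu)$ and the matrices $S_n$. Suppose $\gamma_1>\gamma_2$. Let $N=M\times\mathbf P(\R^d)\times\mathbf P(\R^d)$ and
$$F(x,[v],[\xi])=\bigl(fx,\ [A(x)v],\ [(A(x)^*)^{-1}\xi]\bigr).$$
Let $m$ be the image of $\mu$ under $x\mapsto\hat x=(x,[v(x)],[\xi(x)])$, where $v$ and $\xi$ are given by Fact \ref{fact:oseledets}. This map is an isomorphism of measure preserving systems.

The triple $(N,F,m)$ is an analytic system. For compact $M$ this is clear. If $M$ is a Euclidean space, the restriction of $f$ to a large ball extends to a diffeomorphism of the sphere by the disc theorem \cite{Palais}. Moreover $A(\chi(x)x)$ extends smoothly to the sphere, where $\chi$ is a compactly supported cutoff equal to $1$ on the ball.

For $z=(x,[v],[\xi])$ and $w=(x',[v'],[\xi'])$ in $N$, put
$$\Phi(z,w)=\frac{\langle\xi,v'\rangle^2}{\|\xi\|^2\|v'\|^2}.$$
This function is analytic on $N\times N$. All the functions $\Phi(\cdot,w)$ belong to the finite-dimensional space $\cP$ spanned by the $\xi_i\xi_j/\|\xi\|^2$. By Fact \ref{fact:oseledets} and \eqref{eq:rankone}, almost everywhere
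\begin{equation}\label{eq:diag}
\Phi(z,z)>0,\qquad\tfrac1n\log\Phi(F^nz,F^nz)\to0,
\end{equation}
and, for some $a>0$,
\begin{equation}\label{eq:trace}
|\Tr S_n(x)|=|\beta_n|\Bigl(\Phi(\hat x,F^n\hat x)^{1/2}+O(e^{-an})\Bigr).
\end{equation}
As in \cite{Reddy}, we pass from the trace to the largest eigenvalue through
\begin{equation}\label{eq:sandwich}
|\Tr S_n|\le d\,|\lambda_1(n)|\le d\,\sigma_1(n).
\end{equation}

\begin{theorem}\label{thm:top}
Let $\mu$ be a $K$-measure and suppose $\gamma_1>\gamma_2$. Then for $\mu$-almost every $x$,
$$\lim_{n\to\infty}\frac1n\log|\Tr S_n(x)|=\lim_{n\to\infty}\frac1n\log|\lambda_1(n)|=\gamma_1 .$$
If no hyperplane contains $\xi(x)$ for almost every $x$, then moreover $\log\bigl(\sigma_1(n)/|\lambda_1(n)|\bigr)=O(\log n)$ almost everywhere.
\end{theorem}

\begin{proof}
By \eqref{eq:trace} and \eqref{eq:sandwich}, the first assertion follows once we show that
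\begin{equation}\label{eq:goal}
\liminf_{n\to\infty}\tfrac1n\log\Phi(z,F^nz)\ge0\qquad\text{for $m$-almost every }z .
\end{equation}
If $m$ is a point mass, this is \eqref{eq:diag}. Otherwise, take $\eps>0$ with $e^{-2\eps}>\theta$, and let $G$, $C$, $\alpha$ be given by Lemma \ref{lem:main}. Put
$$E_n=\{z\in G\cap X:\ \Phi(F^nz,F^nz)\ge e^{-\eps n},\ \ \Phi(z,F^nz)\le e^{-2\eps n}\}.$$

Fix a typical atom $Q$ of $\eta$, with conditional measure $\nu$. By \eqref{eq:diam}, after removing a $\nu$-null set we have $\diam F^nQ=O(\theta^n)$. Suppose that $E_n\cap Q$ contains a point $z_0$. Let $w=F^nz_0$ and $P=\Phi(\cdot,w)$. Since $w\in X$,
$$\|P\|\ge\Phi(w,w)\ge e^{-\eps n}.$$
The function $\Phi$ is Lipschitz on $X\times X$. So every $z\in E_n\cap Q$ satisfies
$$P(z)\le\Phi(z,F^nz)+O(\theta^n)<C_Qe^{-2\eps n}\le C_Qe^{-\eps n}\|P\|,$$
where $C_Q$ does not depend on $n$. Lemma \ref{lem:main} gives
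\begin{equation}\label{eq:En}
\nu(E_n)\le C\,C_Q^\alpha\,e^{-\alpha\eps n}.
\end{equation}

By the Borel--Cantelli lemma on each atom, almost every $z$ belongs to only finitely many $E_n$. By \eqref{eq:diag}, the first inequality in the definition of $E_n$ holds for all large $n$. Hence the lower limit in \eqref{eq:goal} is at least $-2\eps$ almost everywhere on $G$, a set of measure greater than $1-\eps$. Letting $\eps\to0$ proves \eqref{eq:goal}.

Under the additional hypothesis $m$ is not a point mass, and $\|\Phi(\cdot,w)\|$ is a positive continuous function of the direction $[v']$ of $w$. It is therefore bounded below. The same argument, applied to $E_n=\{z\in G\cap X:\Phi(z,F^nz)\le n^{-2/\alpha}\}$, gives $\nu(E_n)=O(n^{-2})$. Since $\sigma_1(n)/|\beta_n|\to1$ by \eqref{eq:rankone}, the second assertion follows from \eqref{eq:trace} and \eqref{eq:sandwich}.
\end{proof}

We can now treat all the eigenvalues, with no assumption on the multiplicities of the exponents.

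\begin{theorem}\label{thm:all}
Let $f$ be an analytic diffeomorphism of a compact analytic manifold or a Euclidean space $M$, let $\mu$ be a compactly supported $K$-measure for $f$, and let $A:M\to GL_d(\R)$ be analytic. Then for $\mu$-almost every $x$ the stability exponents exist and equal the Lyapunov exponents:
$$\lim_{n\to\infty}\frac1n\log|\lambda_p(n)|=\gamma_p\qquad\text{for all }1\le p\le d .$$
\end{theorem}

\begin{proof}
For $0\le p\le d$, put
$$\Lambda_n(p)=\frac1n\sum_{i\le p}\log|\lambda_i(n)|,\qquad\Lambda(p)=\sum_{i\le p}\gamma_i .$$
By Remark \ref{rem:wedge}, $\limsup_n\Lambda_n(p)\le\Lambda(p)$ for every $p$.

Call $p$ a corner if $p\in\{0,d\}$ or $\gamma_p>\gamma_{p+1}$. At a corner, $\Lambda_n(p)\to\Lambda(p)$. For $p=d$ this holds because both the product of the $|\lambda_i(n)|$ and the product of the $\sigma_i(n)$ equal $|\det S_n|$. For $0<p<d$ it is Theorem \ref{thm:top} applied to $\wedge^pA$.

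Between consecutive corners $\Lambda$ is affine, while $\Lambda_n$ is concave in $p$. Hence $\liminf_n\Lambda_n(p)\ge\Lambda(p)$ for every $p$. Taking differences in $p$ completes the proof.
\end{proof}

\begin{remark}
The theorem has a version in continuous time, the setting of \cite{GSO}. Let $f^t$ be a complete analytic flow on $\R^d$ or $\T^d$, preserving a compactly supported probability $\mu$ that is a $K$-measure for $f^1$, and let $S_t=Df^t$. Then, for almost every $x$, \eqref{eq:main} holds as the real time $t$ tends to infinity outside a set of finite Lebesgue measure.

Indeed, the lift $F^t$ of the flow preserves $m$, and \eqref{eq:diam}, \eqref{eq:diag} and \eqref{eq:trace} pass from integer to real times by compactness. So \eqref{eq:En} holds for real $t$, and $\int_0^\infty\nu(E_t)\,dt<\infty$. By Fubini's theorem, for almost every $z$ and every $k\ge1$, the set $\{t>0:\Phi(z,F^tz)\le e^{-t/k}\}$ has finite measure. Remove from the time axis a tail of the $k$-th set, of measure less than $2^{-k}$, for every $k$. Then conclude as in the proof of Theorem \ref{thm:all}.
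\end{remark}

Without the $K$-property, Fact \ref{fact:noether} still gives the following.

\begin{theorem}\label{thm:ergodic}
Let $M$, $f$ and $A$ be as in Theorem \ref{thm:all}, and let $\mu$ be any compactly supported ergodic measure.
\begin{enumerate}
\item[(i)] There is an integer $q\ge1$ such that, for almost every $x$, \eqref{eq:main} holds along a subset of $q\N$ of relative density one. If $\mu$ is totally ergodic, one can take $q=1$.
\item[(ii)] Suppose that $\mu$ is mixing and $\gamma_p>\gamma_{p+1}$. Let $v_p$ and $\xi_p$ be the vectors of Fact \ref{fact:oseledets} for $\wedge^pA$. Then
$$\frac{|\lambda_1(n)\cdots\lambda_p(n)|}{\sigma_1(n)\cdots\sigma_p(n)}\longrightarrow|\langle\xi_p(x),v_p(y)\rangle|$$
in distribution, where $x$ and $y$ are independent with law $\mu$. The limit is almost surely positive.
\end{enumerate}
\end{theorem}

\begin{proof}
First suppose $\gamma_1>\gamma_2$, and consider $(N,F,m)$ and $\Phi$ as above. The family of sets $Z\cap X$, with $Z$ analytic, is closed under intersections and under $F^{\pm1}$. By Fact \ref{fact:noether}, it has a member $Y$ that is minimal among the members of positive measure. By Poincar\'e recurrence, $m(Y\cap F^{-q}Y)>0$ for some $q\ge1$. Minimality gives $F^qY\subset Y$. The sets $Y_i=F^iY$, $0\le i<q$, are also minimal, and by ergodicity their union has full measure. If $\mu$ is totally ergodic, then $m(Y)=1$, so $Y=X$ and we can take $q=1$.

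For almost every $w\in Y_i$ we have $\Phi(w,w)>0$. So $\{z\in Y_i:\Phi(z,w)=0\}$ is a member of the family and a proper subset of $Y_i$. It is therefore null. By Fubini's theorem,
\begin{equation}\label{eq:positive}
\Phi>0\qquad(m\times m)\text{-almost everywhere on }Y_i\times Y_i .
\end{equation}

{\bf Proof of part (i).}
For almost every $z\in Y_i$, the sequence $(F^{qk}z)_{k\ge1}$ is equidistributed for a probability $m_z$ carried by $Y_i$. The average of the measures $F^j_*m_z$ over $0\le j<q$ is $m$, so $m_z\le qm$. The set of $k$ with $\Phi(z,F^{qk}z)\le t$ has upper density at most $m_z\{\Phi(z,\cdot)\le t\}$. By \eqref{eq:positive}, this tends to $0$ with $t$. Hence $\Phi(z,F^{qk}z)\ge1/k$ on a set of $k$ of density one. By \eqref{eq:trace} and \eqref{eq:sandwich}, $\frac1n\log|\lambda_1(n)|\to\gamma_1$ along the corresponding $n=qk$.

In general, apply this to $\wedge^pA$ at each corner $0<p<d$. Take a common multiple of the resulting integers $q$, and intersect the sets of times. Then conclude as in the proof of Theorem \ref{thm:all}.

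\smallskip
{\bf Proof of part (ii).}
By Remark \ref{rem:wedge} we may assume $p=1$. The matrix $v(f^nx)\xi(x)^*$ has norm $1$ and spectral radius $|\langle\xi(x),v(f^nx)\rangle|$. The spectral radius is uniformly continuous on bounded sets, so \eqref{eq:rankone} gives
$$\frac{|\lambda_1(n)|}{\sigma_1(n)}-|\langle\xi(x),v(f^nx)\rangle|\longrightarrow0$$
almost everywhere. By mixing, $(\xi(x),v(f^nx))$ converges in distribution to $(\xi(x),v(y))$. Positivity of the limit is \eqref{eq:positive} with $Y=X$.
\end{proof}

\begin{remark}
Suppose that the Lyapunov exponents are distinct. If $\mu$ is mixing, Theorem \ref{thm:ergodic}(ii) shows that each sequence $\log(|\lambda_p(n)|/\sigma_p(n))$ is tight. So any limit law for the $\log\sigma_p(n)$, with a normalisation tending to infinity, also holds for the $\log|\lambda_p(n)|$. This is the analogue of the fluctuation result of \cite{Reddy}. If $\mu$ is a $K$-measure, Theorem \ref{thm:all} shows that, almost surely, the eigenvalues have distinct moduli for all large $n$, and so they are all real. For independent isotropic matrices, compare \cite{Reddy2}.
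\end{remark}

The hypotheses of Theorem \ref{thm:all} are known to hold in the classical examples.

\begin{corollary}\label{cor:examples}
The relation \eqref{eq:main} holds almost everywhere for every analytic $A$, and in particular for $A=Df$ when $M$ is a Euclidean space or a torus, in each of the following cases.
\begin{enumerate}
\item[(a)] $f$ is the time-$t$ map, $t>0$, of the Lorenz equations with the classical parameters, and $\mu$ is the physical measure of the attractor.
\item[(b)] $\mu$ is a totally ergodic SRB measure of an analytic diffeomorphism $f$, and $Df$ has no zero exponent.
\item[(c)] $f$ is a polynomial automorphism of $\C^2$ with positive entropy, and $\mu$ is its measure of maximal entropy.
\item[(d)] $\mu$ is the equilibrium state of a H\"older potential on a mixing hyperbolic basic set of an analytic diffeomorphism $f$.
\end{enumerate}
If the measure in (b) is only ergodic, \eqref{eq:main} holds almost everywhere along all the multiples of some integer $q$.
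\end{corollary}

\begin{proof}
In the four cases $\mu$ is Bernoulli, by \cite{LMP}, \cite{Led}, \cite{BLS} and \cite{Bowen} respectively. In (a), the derivative of $x^2+y^2+z^2$ along the flow is a quadratic form. So the flow is complete, and $f$ is an analytic diffeomorphism of $\R^3$. For the last assertion, by \cite{Led} an ergodic SRB measure without zero exponents splits into $q$ cyclically permuted pieces, on each of which $f^q$ is Bernoulli. Apply Theorem \ref{thm:all} to $f^q$ and $S_q$ on each piece.
\end{proof}

The SRB measures of the H\'enon attractors constructed in \cite{BY} are ergodic and have no zero exponent, so the corollary applies to them.

We finish with the two counterexamples. Like those of \cite{AB,AS}, they rest on a rotation that exchanges the expanding and contracting directions. In both, $H$ is the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\T^2$, and $O_\vartheta$ is the rotation of the plane by the angle $2\pi\vartheta$.

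\begin{example}[Smoothness is not enough]\label{ex:smooth}
Take two concentric discs $\Delta'\subset\Delta$ in $\T^2$, of different radii. Let $\psi$ be a $C^\infty$ diffeomorphism that rotates each circle about their centre, by a quarter turn inside $\Delta'$ and not at all outside $\Delta$. It preserves area. So $f=\psi H\psi^{-1}$ is a $C^\infty$ Anosov diffeomorphism, it is Bernoulli for the area, and $\gamma_1>0$.

If $x\notin\overline\Delta$ and $H^nx$ is interior to $\Delta'$, then $Df^n(x)=O_{1/4}H^n$. This matrix has determinant $1$. Its trace is $0$, because $H^n$ is symmetric and $O_{1/4}$ is antisymmetric. So its eigenvalues are $\pm i$. For almost every $x\notin\overline\Delta$, these times $n$ have positive density in every progression $q\N$. Thus the conclusions of Theorem \ref{thm:all} and Theorem \ref{thm:ergodic}(i) both fail.
\end{example}

\begin{example}[Total ergodicity and positive entropy are not enough]\label{ex:K}
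On $\T\times\T^2$, let
$$f(\vartheta,y)=(\vartheta+a,Hy),\qquad A(\vartheta,y)=O_{\vartheta+a}\begin{pmatrix}2&0\\0&1/2\end{pmatrix}O_{-\vartheta}.$$
Both maps are analytic. For irrational $a$, Lebesgue measure is totally ergodic and has positive entropy. We have $\gamma_1=\log2$, $\det S_n=1$ and $\Tr S_n=(2^n+2^{-n})\cos2\pi na$.

The numbers $a$ such that $|\cos2\pi na|<4^{-n}$ for infinitely many $n$ form a dense $G_\delta$ set, so we may choose an irrational one. At these times $|\Tr S_n|<2$, and both eigenvalues have modulus $1$. Hence \eqref{eq:main} fails at every point.
\end{example}

\begin{thebibliography}{99}

\bibitem{AS} R. Aoun and C. Sert, \emph{Law of large numbers for the spectral radius of random matrix products}, Amer. J. Math. \textbf{143} (2021), 995--1010.

\bibitem{AB} A. Avila and J. Bochi, \emph{A formula with some applications to the theory of Lyapunov exponents}, Israel J. Math. \textbf{131} (2002), 125--137.

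\bibitem{AEM} A. Avila, A. Eskin and M. M\"oller, \emph{Symplectic and isometric $SL(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. \textbf{732} (2017), 1--20.

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. \textbf{112} (1993), 77--125.

\bibitem{BY} M. Benedicks and L.-S. Young, \emph{Sinai--Bowen--Ruelle measures for certain H\'enon maps}, Invent. Math. \textbf{112} (1993), 541--576.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{Bowen} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{Cohen} J. E. Cohen, \emph{Subadditivity, generalized products of random matrices and operations research}, SIAM Rev. \textbf{30} (1988), 69--86.

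\bibitem{Frisch} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. \textbf{4} (1967), 118--138.

\bibitem{GSO} I. Goldhirsch, P.-L. Sulem and S. A. Orszag, \emph{Stability and Lyapunov stability of dynamical systems: a differential approach and a numerical method}, Phys. D \textbf{27} (1987), 311--337.

\bibitem{Gui} Y. Guivarc'h, \emph{Produits de matrices al\'eatoires et applications aux propri\'et\'es g\'eom\'etriques des sous-groupes du groupe lin\'eaire}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 483--512.

\bibitem{KLW} D. Kleinbock, E. Lindenstrauss and B. Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. \textbf{10} (2004), 479--523.

\bibitem{Led} F. Ledrappier, \emph{Propri\'et\'es ergodiques des mesures de Sina\"{\i}}, Publ. Math. IH\'ES \textbf{59} (1984), 163--188.

\bibitem{LS} F. Ledrappier and J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 203--219.

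\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms. Part I}, Ann. of Math. \textbf{122} (1985), 509--539.

\bibitem{LMP} S. Luzzatto, I. Melbourne and F. Paccaut, \emph{The Lorenz attractor is mixing}, Comm. Math. Phys. \textbf{260} (2005), 393--401.

\bibitem{MR} N. Mart\'{\i}nez Ramos, \emph{Asymptotic behavior of the spectral radius of locally constant strongly irreducible cocycles}, arXiv:2507.19624.

\bibitem{Morris} I. D. Morris, \emph{The generalised Berger--Wang formula and the spectral radius of linear cocycles}, J. Funct. Anal. \textbf{262} (2012), 811--824.

\bibitem{Palais} R. S. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. \textbf{11} (1960), 274--277.

\bibitem{Pen} A. P\'eneau, \emph{Limit theorems for a strongly irreducible product of independent random matrices under optimal moment assumptions}, arXiv:2402.05751.

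\bibitem{Reddy} N. K. Reddy, \emph{Lyapunov exponents and eigenvalues of products of random matrices}, arXiv:1606.07704.

\bibitem{Reddy2} N. K. Reddy, \emph{Equality of Lyapunov and stability exponents for products of isotropic random matrices}, arXiv:1601.02888.

\end{thebibliography}

\end{document}
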